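\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\wt}[1]{\langle #1\rangle}

\title[]{Decomposition of Eisenstein sheaves and\\ Hodge numbers of hyperquot schemes}
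\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we decompose Laumon's Eisenstein sheaves for the trivial local system into simple perverse sheaves, in every rank and genus. The constituents are indexed by a nilpotent orbit and an irreducible representation of its centralizer, and their graded multiplicities obey an explicit recursion on partitions. The same recursion gives the Hodge numbers of the hyperquot schemes of a general vector bundle, for every type of flag and all degrees.
\end{abstract}
\maketitle

\section{Introduction}
\let\thefootnote\relax\footnotetext{\noindent\emph{2020 Mathematics Subject Classification}. Primary: 14D24. Secondary: 14H60, 14C05, 11F70.

\emph{Key words and phrases}: Eisenstein sheaves, hyperquot schemes, decomposition theorem.}

Let $C$ be a smooth connected complex projective curve of genus $g$, and let $\Bun_{N,D}$ be the stack of vector bundles of rank $N$ and degree $D$ on $C$. Fix a composition $\m=(m_1,\ldots,m_k)$ of $N$ and a vector $\dd\in\ZZ^k$ with sum $D$. For $F\in\Bun_{N,D}$, the chains of subsheaves $0=S_0\subset S_1\subset\ldots\subset S_k=F$ with $S_a/S_{a-1}$ of rank $m_a$ and degree $d_a$ form a projective scheme $Q_{\m,\dd}(F)$, known as the hyperquot scheme. These schemes are the fibers of a smooth stack over $\Bun_{N,D}$, introduced by Laumon \cite{Laumon}. The direct image of its constant perverse sheaf is the Eisenstein sheaf $\Eis_{\m,\dd}$.

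By the decomposition theorem \cite{BBD}, $\Eis_{\m,\dd}$ is a sum of shifted simple perverse sheaves. They are of interest for two reasons. In the geometric Langlands program, they are the building blocks of the geometric Eisenstein series \cite{Laumon,BG} at the most degenerate parameter, the trivial local system. In the theory of Hall algebras of curves \cite{Kapranov,SV}, they play the role of Lusztig's canonical basis. Schiffmann described them in genus $0$ and $1$ \cite{Sch-lectures,Sch-elliptic}, where vector bundles can be classified. In higher genus, we know of no determination of the summands and their multiplicities beyond rank two.

The problem is already serious at a general bundle $F$. There, $Q_{\m,\dd}(F)$ is smooth and the question is to find its cohomology. Betti numbers of hyperquot schemes have usually been obtained from torus actions. This was done by Str\o mme \cite{Stromme} and Chen \cite{Chen} on $\mathbb{P}^1$, by Bifet \cite{Bifet} for torsion quotients, and by Monavari and Ricolfi \cite{MR} for split bundles whose hyperquot schemes are unobstructed. A general bundle in genus $g\geq 2$ is stable, so no such action is available. For line subsheaves, one may use instead the Lefschetz theory of Fulton and Lazarsfeld \cite{FL}. In higher rank, the known results include the number of maximal subbundles \cite{Holla}, the irreducibility and Picard groups of Quot schemes of large degree \cite{PR,GS}, and virtual intersection numbers \cite{MO,OSX}. Intersection numbers yield Euler characteristics, but they do not separate the cohomological degrees.

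The purpose of this paper is to solve both problems. We gather all the degrees $\dd$ in a generating series and regard it as a rational function of the variable $t$ that records the cohomological degree. Its residues turn out to be given by flags of more degenerate type. The main point is that it stays bounded as $t\to\infty$, so the residues determine it up to a term independent of $t$.

In Section \ref{sec:setup}, we introduce these series. Let $[\Eis_{\m,\dd}]=\sum_i t^i\,[\pH^i(\Eis_{\m,\dd})]$ and
\begin{equation}\label{eq:Z}
Z_\m(t,\uu)=\prod_{a<b}(u_a/u_b)^{m_a(g-1)}\sum_{\dd}\,[\Eis_{\m,\dd}]\,u_1^{d_1}\cdots u_k^{d_k}.
\end{equation}
We write $\wt m=\{m-1,m-3,\ldots,1-m\}$ and $[m]=\sum_{i\in\wt m}t^i$, and we set
$$
\pi_l(x)=t^l+t^{-l}-x-x^{-1},\qquad \xi(x)=(x+x^{-1}+2)^g,\qquad
\gamma_m=\prod_{l=2}^m\Big([l]\prod_{i=1}^{l-1}\big(-\xi(t^{2i-1})\big)\Big).
$$
From them, we form the Laurent polynomials
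\begin{align*}
\Pi_\m&=\prod_{a<b}\ \prod_{i\in\wt{m_a}}\pi_{m_b+1+i}(u_b/u_a),\\
\Gamma_\m&=\prod_a\gamma_{m_a}\prod_{a<b}\ \prod_{i\in\wt{m_a}}\ \prod_{j\in\wt{m_b-1}}\big(-\xi(t^{i+j}u_b/u_a)\big).
\end{align*}

Section \ref{sec:finite} studies the analogue of $Z_\m$ over finite fields. We show that $\Psi_\m=\Pi_\m Z_\m$ is a Laurent polynomial, and that all the products $\Gamma_\m\Psi_\m$ are specializations of one symmetric polynomial. We then bound the mean square of $\Psi_\m$ using the spectral decomposition of Langlands \cite{Langlands,Morris,MW}. In Section \ref{sec:transfer}, this estimate is turned into a statement about perverse sheaves and Hodge numbers.

Section \ref{sec:decomposition} contains the decomposition. We call $\m$ a \emph{partition} if $m_1\leq\ldots\leq m_k$. In that case, let $G_\m=\prod_i\GL_{k_i}(\CC)$, where $k_i$ is the number of parts equal to $i$. This is the reductive centralizer of a nilpotent matrix of Jordan type $\m$, and its characters are Laurent polynomials in $\uu$. The roots of $\Pi_\m$ in the variable $t$ are the solutions $t_0$ of
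\begin{equation}\label{eq:roots}
t_0^{\,m_a+m_b-2j}=u_a/u_b,\qquad a\neq b,\quad 0\leq j<\min(m_a,m_b).
\end{equation}
For such a root, let $(\m',\uu')$ be obtained by replacing the pairs $(m_a,u_a)$ and $(m_b,u_b)$ with
$$
\big(m_a+m_b-j,\ t_0^{m_a-j}u_b\big)\quad\textrm{and}\quad\big(j,\ t_0^{m_b-j}u_b\big),
$$
dropping the second one if $j=0$, and reordering so that $\m'$ is a partition. We define
\begin{equation}\label{eq:R}
R_\m(t,\uu)=\sum_{t_0}\frac{1}{t-t_0}\cdot\frac{\Gamma_{\m'}(t_0,\uu')\,\Psi_{\m'}(t_0,\uu')}{\Gamma_\m(t_0,\uu)\,\partial_t\Pi_\m(t_0,\uu)}.
\end{equation}
Each $\m'$ has a larger sum of squares than $\m$, and $R_{(N)}=0$. Thus the following result (Theorem \ref{thm:decomposition}) is a finite recursion for all the graded multiplicities.

\begin{theorem*}
The simple constituents of the Eisenstein sheaves on $\Bun_{N,D}$ are in bijection with the pairs $(\m,\chi)$, where $\m$ is a partition of $N$ and $\chi$ is an irreducible character of $G_\m$ of total degree $D$. Denote them by $\cP_{\m,\chi}$.
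\begin{itemize}
\item If $\m$ is a partition, then
$$
Z_\m(t,\uu)=\sum_\chi\chi(\uu)\,[\cP_{\m,\chi}]+R_\m(t,\uu).
$$
\item The product $\Gamma_\m\Pi_\m Z_\m$ does not change when the pairs $(m_a,u_a)$ are permuted. This determines $Z_\m$ for every composition.
\end{itemize}
\end{theorem*}

Finally, Section \ref{sec:hodge} deals with a general bundle. For a smooth projective variety $X$, let $H(X)=\sum h^{i,j}(X)\,t^{i+j}s^{i-j}$. At $t=-s$, this polynomial becomes the Hirzebruch genus $\chi_{-y}(X)$ with $y=s^2$. For hyperquot schemes, the genus is a finite sum of explicit residues (Proposition \ref{prop:chiy}), and we recover all the Hodge numbers from it (Theorem \ref{thm:hodge}).

\begin{theorem*}
Replace $[\Eis_{\m,\dd}]$ in \eqref{eq:Z} with $t^{-\dim Q}H(Q)$, where $Q=Q_{\m,\dd}(F)$ for a general bundle $F$, and take $\xi(x)=(x+x^{-1}+s+s^{-1})^g$.
\begin{itemize}
\item If $\m$ is a partition, then
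$$
Z_\m(t,\uu)=Z_\m(-s,\uu)+R_\m(t,\uu)-R_\m(-s,\uu).
$$
\item The product $\Gamma_\m\Pi_\m Z_\m$ does not change when the pairs $(m_a,u_a)$ are permuted.
\end{itemize}
\end{theorem*}

Several ingredients are classical. The rationality of Eisenstein series and the constancy of their top residue go back to Harder \cite{Harder}. The symmetric polynomial of Section \ref{sec:finite} is a form of the shuffle description of the Hall algebra \cite{Kapranov,SV}, and its divisibility properties are wheel conditions in the sense of \cite{NSS}. Recognizing simple perverse sheaves by their asymptotic orthonormality is an idea of Lusztig \cite{Lusztig}; see also Katz \cite{Katz}. Our contribution is to read the Plancherel formula as a bound on the degree in $t$, which is exactly strong enough for interpolation.

It would be interesting to treat other reductive groups. There, the spectrum also contains residual forms attached to non-regular distinguished nilpotent orbits, and we do not know the generic ranks of the corresponding sheaves. Another natural question is to find the support of each $\cP_{\m,\chi}$. Our labels are those of the Lusztig--Vogan bijection \cite{Bezrukavnikov}, which suggests an analogue of this bijection in every genus.

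\section{Eisenstein sheaves and hyperquot schemes}\label{sec:setup}

In this section, we fix the notation and describe the three ways in which the series $Z_\m$ will be evaluated.

\subsection{Laumon's compactification}
We write $r_a=m_1+\ldots+m_a$, $\|\m\|=\sum_a m_a^2$ and
$$
\delta=\delta(\m,\dd)=\sum_{a<b}\big(m_ad_b-m_bd_a+m_am_b(1-g)\big).
$$
The stack of pairs $(F,S_\bullet)$ is smooth of dimension $N^2(g-1)+\delta$, and its map $p$ to $\Bun_{N,D}$ is representable and projective \cite{Laumon}. By definition,
$$
\Eis_{\m,\dd}=Rp_*\CC[N^2(g-1)+\delta].
$$
By generic smoothness, $Q_{\m,\dd}(F)$ is empty or smooth of dimension $\delta$ for $F$ in a dense open substack. This is what we mean by a general bundle.

The stack $\Bun_{N,D}$ is the union of the open substacks $U$ of finite type defined by an upper bound on the slopes of subsheaves. Identities between sheaves will always be understood after restriction to each such $U$. On $U$, the sums $d_1+\ldots+d_a$ that occur are bounded above. Hence $Z_\m$ is a monomial times a power series in $u_2/u_1,\ldots,u_k/u_{k-1}$.

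\subsection{The three realizations}\label{sec:realizations}
By an \emph{expression} we mean a finite $\ZZ[t^{\pm1}]$-linear combination of smooth equidimensional stacks $X$ with a representable projective map $p:X\to U$. We evaluate expressions by linearity, using one of the following rules.
\begin{itemize}
\item The \emph{sheaf realization} of $X$ is $t^{\dim X-\dim U}\sum_i t^i[\pH^i(Rp_*\CC[\dim X])]$. It lies in the free $\ZZ[t^{\pm1}]$-module on the simple perverse sheaves on $U$.
\item The \emph{Hodge realization} of $X$ is $H(X_F)$, for $F$ general.
\item After spreading out and reducing to a finite field $\FF_q$, the \emph{counting realization} of $X$ is the function $F\mapsto\#X_F(\FF_q)$. Here $t$ is either of the two real square roots of $q$.
\end{itemize}

The coefficients of \eqref{eq:Z} are the realizations of $t^{-\delta}$ times Laumon's stack. Thus $Z_\m$ makes sense in the three settings. So does $\xi$, if we define it by
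\begin{equation}\label{eq:zeta}
\zeta(x)=\sum_{n\geq0}[C^{(n)}]\,x^n=\frac{(tx)^g\,\xi(tx)}{(1-x)(1-t^2x)},
\end{equation}
where the symmetric power $C^{(n)}$ acts on expressions by cartesian product. In the sheaf and Hodge realizations, Macdonald's formula gives the two values of $\xi$ in the introduction. In the counting realization, $\xi$ is the normalized numerator of the zeta function of $C$. It satisfies $\xi(x)=\xi(x^{-1})$, its zeros lie on the unit circle, and the Jacobian has $t^g\xi(t)$ rational points.

\section{Eisenstein series over finite fields}\label{sec:finite}

Throughout this section, $C$ is a curve over $\FF_q$ and we use the counting realization. We write $Z_\m(F;\uu)$ when the bundle needs to be displayed.

\subsection{Saturation}
Let $E_\m(F;\uu)=\sum t^{-\delta}u_1^{d_1}\cdots u_k^{d_k}$, where the sum runs over the flags of \emph{subbundles} of $F$ of type $\m$. Up to a constant and to the signs of the variables, this is the unramified Eisenstein series induced from the trivial representation of $\prod_a\GL_{m_a}$. Its unitary axis is $|u_1|=\ldots=|u_k|=1$.

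\begin{lem}\label{lem:saturation}
We have $Z_\m=\nu_\m E_\m$, where
$$
\nu_\m=\prod_{a<b}\ \prod_{i\in\wt{m_a}}(u_b/u_a)^{1-g}\,\zeta\big(t^{\,i-m_b-1}u_b/u_a\big).
$$
\begin{proof}
Fix the generic fiber of the flag, and choose $S_{k-1},S_{k-2},\ldots$ in turn. Given $S_b$, the sheaf $S_{b-1}$ has finite colength in its saturation in $S_b$. This saturation is a known bundle, with a flag of type $(m_1,\ldots,m_{b-1})$. Let $l_a$ be the colength of $S_{b-1}$ in its $a$-th graded piece.

The subsheaves of finite colength in a bundle of rank $m$ are counted by $\prod_{i=0}^{m-1}\zeta(q^ix)$. Once the graded pieces of $S_{b-1}$ are chosen, there are $\prod_a q^{\,l_a(r_{b-1}-r_a)}$ ways of lifting them. The colength $l_a$ moves $l_a$ units of degree from $d_a$ to $d_b$, which increases $\delta$ by $l_a\big(m_a+m_b+2(r_{b-1}-r_a)\big)$. Hence the pair $(a,b)$ contributes $\prod_{i=0}^{m_a-1}\zeta(t^{2i-m_a-m_b}u_b/u_a)$. Together with the monomial in \eqref{eq:Z}, this gives $\nu_\m$.
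\end{proof}
\end{lem}

\subsection{Complete flags}
For $\m=(1,\ldots,1)$, we denote the variables by $\zz=(z_1,\ldots,z_N)$ and we put $\Phi=\Psi_{(1,\ldots,1)}$. By Lemma \ref{lem:saturation}, $\Phi=E_{(1,\ldots,1)}\prod_{i<j}\kappa(z_j/z_i)$, where
$$
\kappa(x)=x^{1-g}\pi_2(x)\,\zeta(t^{-2}x)=-t^{-g}\,\xi(x/t)\,\frac{1-t^2x}{1-x}.
$$
Here we have used \eqref{eq:zeta} and the factorization $\pi_l(x)=-x^{-1}(1-t^lx)(1-t^{-l}x)$.

Now, split $\zz$ into consecutive blocks $\zz_1,\ldots,\zz_k$ of sizes $m_1,\ldots,m_k$. A complete flag consists of a flag of type $\m$ and a complete flag in each graded piece $F_a$. Since $\delta$ is additive, we get
\begin{equation}\label{eq:stages}
\Phi(F;\zz)=\Big(\sum t^{-\delta}\prod_a\Phi(F_a;\zz_a)\Big)\prod_{a<b}\ \prod_{z\in\zz_a,\,z'\in\zz_b}\kappa(z'/z).
\end{equation}
The sum runs over the flags of subbundles of type $\m$, and only finitely many of them contribute to given total degrees in the blocks.

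\begin{prop}\label{prop:symmetric}
The series $\Phi(F;\zz)$ is a symmetric Laurent polynomial. Its exponents lie in a finite set that only depends on $g$, $N$, $D$ and an upper bound for the slopes of the subsheaves of $F$.
\begin{proof}
Suppose first that $N=2$. Let $n_e$ be the number of line subsheaves $L\subset F$ such that $L^{-1}\otimes F$ has Euler characteristic $e$. Then $\delta=e+g-1$ and
$$
Z_{(1,1)}=t^{1-g}(z_1z_2)^{D/2}\sum_{e\equiv D\ (2)}t^{-e}n_e\,(z_2/z_1)^{e/2}.
$$
Since $F^*\cong F\otimes\det F^{-1}$, Serre duality and Riemann--Roch give
$$
t^{-e}n_e-t^{e}n_{-e}=t^g\xi(t)\,\frac{t^e-t^{-e}}{q-1}.
$$
The generating series of the right-hand side is annihilated by $\pi_2(z_2/z_1)$. Therefore, the coefficients of $\Phi$ are symmetric. The exponent of $z_1$ is bounded above, so $\Phi$ is a Laurent polynomial.

For general $N$, apply \eqref{eq:stages} with one block $(z_i,z_{i+1})$ and all the other blocks of size one. It shows that the coefficients of $\Phi$ are invariant under each simple transposition. The exponent of $z_1$ is bounded above in terms of the slopes, so the same holds for every exponent. As their sum is $D$, the result follows.
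\end{proof}
\end{prop}

\subsection{Partial flags}
The \emph{segment} of length $m$ and center $u$ is the tuple $(t^iu)_{i\in\wt m}$. We denote by $\zz_\m(\uu)$ the concatenation of the segments of lengths $m_a$ and centers $u_a$.

\begin{prop}\label{prop:segments}
For every composition $\m$, we have $\Phi(F;\zz_\m(\uu))=\Gamma_\m(\uu)\,\Psi_\m(F;\uu)$.
\begin{proof}
For $k=1$, the claim is that $\Phi$ takes the value $\gamma_Nu^D$ on a segment. We argue by induction on $N$, the case $N=1$ being trivial.

Suppose that $k\geq2$. By the induction hypothesis, the sum in \eqref{eq:stages} specializes to $E_\m\prod_a\gamma_{m_a}$. For the remaining factor, we use the identity
$$
\prod_{j\in\wt n}\kappa(t^jw)=w^{1-g}\,\pi_{n+1}(w)\,\zeta(t^{-n-1}w)\prod_{j\in\wt{n-1}}\big(-\xi(t^jw)\big).
$$
Indeed, the left-hand side telescopes, and both sides are equal to
$$
(-1)^nt^{-ng}\,\frac{1-t^{n+1}w}{1-t^{1-n}w}\prod_{j\in\wt n}\xi(t^{j-1}w).
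$$
Take $n=m_b$ and $w=t^iu_b/u_a$, and multiply over $i\in\wt{m_a}$ and $a<b$. The factorization of $\pi_l$ gives
\begin{equation}\label{eq:pi}
\prod_{i\in\wt m}\pi_{n+1}(t^ix)=\prod_{i\in\wt m}\pi_{n+1+i}(x).
\end{equation}
Thus \eqref{eq:stages} becomes $\Gamma_\m\Pi_\m\nu_\m E_\m$, which is $\Gamma_\m\Psi_\m$ by Lemma \ref{lem:saturation}.

It remains to deduce the case $k=1$. Consider $\m=(1,N-1)$, and put $x=u_2/u_1$ and $e=-d_1$. For large $e$, the hyperquot scheme is a projective bundle over a Picard variety, so
\begin{equation}\label{eq:lines}
\#Q_{\m,\dd}(F)=t^g\xi(t)\,\frac{q^{\delta+1-g}-1}{q-1},\qquad\delta=D+Ne+(N-1)(1-g).
\end{equation}
In particular, $\Psi_\m=\pi_N(x)Z_\m$ is a Laurent polynomial. At $u_1=t^{N-1}u$ and $u_2=t^{-1}u$, the tuple $\zz_\m(\uu)$ is a single segment and $x=t^{-N}$. Summing the geometric series that has a pole there, we find $\Psi_\m=-[N]\,\xi(t)\,u^D$. At the same point, $\Gamma_\m=\gamma_{N-1}\prod_{i=2}^{N-1}(-\xi(t^{2i-1}))$. Their product is $\gamma_Nu^D$, as required.
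\end{proof}
\end{prop}

\begin{prop}\label{prop:polynomial}
The series $\Psi_\m(F;\uu)$ is a Laurent polynomial, with exponents bounded as in Proposition \ref{prop:symmetric}.
\begin{proof}
The constants $\gamma_m$ are non-zero, so we must show that $\Phi(F;\zz_\m(\uu))$ is divisible by the other factors of $\Gamma_\m$. Let $\Xi(x)=\prod_{j\in\wt{n-1}}\xi(t^jx)$, and evaluate $\Phi$ at a free variable $z$ followed by the segment of length $n$ and center $u$. In rank $n+1$, the result is divisible by $\Xi(u/z)$, by \eqref{eq:lines} and Proposition \ref{prop:segments}. By \eqref{eq:stages}, with a first block of size $n+1$, this remains true in higher rank with the extra variables left free.

By symmetry, the same holds for each free variable $z$. The polynomials $\Xi(u/z)$ are pairwise coprime, so their product divides as well. Now take $n=m_b$ and $u=u_b$, and specialize the free variables to the other segments. We get the divisibility by the factor of $\Gamma_\m$ attached to each pair $a<b$. The factors attached to different pairs are again coprime, and the claim follows. The bound on the exponents follows by comparing Newton polytopes.
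\end{proof}
\end{prop}

\subsection{The mean square}
From now on in this section, $\m$ is a partition. Let $W_\m$ be the Weyl group of $G_\m$. For a function $f$ on $\Bun_{N,D}(\FF_q)$, we write $\|f\|^2=\sum_F|f(F)|^2/\#\mathrm{Aut}(F)$.

The stack of bundles with a flag of subbundles of type $(\m,\dd)$ has mass $q^{\delta}v_\m$, where
$$
v_\m=q^{2(g-1)\sum_{a<b}m_am_b}\prod_a\#\Bun_{m_a,d_a}(\FF_q).
$$
By Siegel's mass formula, $v_\m$ is independent of $\dd$ and equals $q^{N^2(g-1)}(1+O(q^{-1/2}))$. We will use the following part of the spectral decomposition (\cite{Langlands}, and \cite{Morris}, \cite[Chapter VI]{MW} for function fields). The integrals are taken over the compact torus, with Haar measure of total mass one.

\begin{thm}[Langlands, Morris]\label{thm:plancherel}
The rational function $E_\m(F;\uu)$ has no poles on the torus $|u_a|=1$. If $\varphi$ is a smooth function on this torus, homogeneous of degree $-D$, then
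$$
\Big\|\int\varphi\,E_\m\Big\|^2\leq|W_\m|\,v_\m\int|\varphi|^2.
$$
The functions $\int\varphi\,E_\m$ attached to different partitions are orthogonal.
\end{thm}

\begin{rmk}
The trivial representation of the Levi subgroup belongs to its discrete spectrum, so the general theory applies. It expresses the left-hand side as a sum over $W_\m$. The term of the identity is the squared norm of the inducing datum, which is $v_\m\int|\varphi|^2$. The other terms are no larger in absolute value, because the intertwining operators are unitary.
\end{rmk}

The indices $m_b+1+i$ in $\Pi_\m$ are at least $2$. Hence $\Pi_\m$ is monic in $t$ of degree
$$
K_\m=\sum_{a<b}m_a(m_b+1).
$$
By Propositions \ref{prop:symmetric} and \ref{prop:segments}, $\Psi_\m$ is invariant under $W_\m$. We expand it in irreducible characters of $G_\m$ as
$$
t^{-K_\m}\Psi_\m=\sum_\chi A_{\m,\chi}\,\chi(\uu).
$$
Let $\Delta$ be the product of $1-u_b/u_a$ over the pairs $a<b$ with $m_a=m_b$. By Weyl's character formula, $A_{\m,\chi}$ is a coefficient of $t^{-K_\m}\Delta\,\Pi_\m Z_\m$. In particular, it is an expression in the sense of Section \ref{sec:realizations}.

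\begin{prop}\label{prop:meansquare}
Let $\alpha=\sum n_{\m,\chi}A_{\m,\chi}$ be a finite sum with integer coefficients. As the finite field grows,
$$
\limsup\ q^{-N^2(g-1)}\|\alpha\|^2\leq\sum n_{\m,\chi}^2 .
$$
\begin{proof}
By orthogonality, we may suppose that a single partition $\m$ occurs. Put $\theta=\sum_\chi n_{\m,\chi}\chi$. Weyl's integration formula gives $\alpha=\int\varphi\,E_\m$, with
$$
\varphi=|W_\m|^{-1}\,\overline{\theta\Delta}\cdot(t^{-K_\m}\Pi_\m)\cdot(\Delta\,\nu_\m).
$$
The factors of $\nu_\m$ are of the form $\zeta(t^{-l}u_b/u_a)$ with $l\geq2$. The value $l=2$ occurs only if $m_a=m_b$, and then it occurs once. By \eqref{eq:zeta}, as $q\to\infty$, both $(1-x)\zeta(t^{-2}x)$ and $\zeta(t^{-l}x)$ for $l>2$ tend to $1$ uniformly on $|x|=1$. Also $t^{-K_\m}\Pi_\m\to1$.

Therefore $\varphi$ is smooth and $|\varphi|$ tends uniformly to $|\theta\Delta|/|W_\m|$. By Theorem \ref{thm:plancherel}, the upper limit is at most $|W_\m|^{-1}\int|\theta\Delta|^2=\sum n_{\m,\chi}^2$.
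\end{proof}
\end{prop}

\section{From point counts to sheaves}\label{sec:transfer}

We return to the complex curve $C$. The next result carries the previous section over to the other two realizations. Its last step is the usual way of deducing Hodge numbers from point counts, as in \cite{Ito}.

\begin{prop}\label{prop:transfer}
Let $\alpha$ be an expression on $U$. Suppose that, for every reduction to a finite field and for both signs of $t$, we have $\limsup q^{-\dim U}\|\alpha\|^2\leq c$ along the finite extensions of that field.
\begin{enumerate}
\item The sheaf and Hodge realizations of $\alpha$ contain no positive power of $t$.
\item If $\sum n_i[\cL_i]$ is the coefficient of $t^0$ in the sheaf realization, with the $\cL_i$ simple and distinct, then $\sum n_i^2\leq c$.
\end{enumerate}
In particular, if all the counting realizations of $\alpha$ vanish, then so do the other two.
\begin{proof}
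Write $U=[T/\GL_M]$ with $T$ a smooth irreducible variety. Pullback to $T$ preserves simple perverse sheaves and distinguishes them, so we work on $T$. Spread out over a finitely generated subring of $\CC$. After localizing this ring, the decompositions of the finitely many complexes involved are the same over $\CC$ and over the geometric closed points \cite[Section 6.1]{BBD}.

Fix a closed point, with residue field $\FF_{q_0}$, and let $q=q_0^n$. If $\cL$ and $\cL'$ are simple perverse sheaves of weight zero on $T$ over $\FF_{q_0}$, then
\begin{equation}\label{eq:orthogonality}
\sum_{x\in T(\FF_q)}\tr_{\cL}(x)\,\overline{\tr_{\cL'}(x)}=\tr\big(\mathrm{Fr}^n,\mathrm{Hom}_{\overline{\FF}_{q_0}}(\cL',\cL)\big)+O(q^{-1/2}),
\end{equation}
cf.\ \cite[Section 1.7]{Katz}. On the open parts of the supports where the sheaves are lisse, this is the trace formula with Deligne's bounds \cite{Deligne}. The other strata are negligible by the support condition for intermediate extensions. The eigenvalues of Frobenius in \eqref{eq:orthogonality} have absolute value one. The eigenvalue $1$ occurs once if $\cL\cong\cL'$, and it does not occur otherwise.

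Let $B$ be a virtual sum of such sheaves. By \eqref{eq:orthogonality}, the sequence $\sum_x|\tr_B(x)|^2$ has positive Ces\`aro mean if $B\neq0$. Moreover, choose a sequence of exponents $n$ along which the powers of all the eigenvalues tend to $1$. Along it, the sum tends to the sum of the squares of the geometric multiplicities in $B$.

For either sign of $t$, the function $t^{-\dim T}\alpha$ is the trace function of a virtual mixed perverse sheaf, formed with half Tate twists. By hypothesis, the sum of its squares over $T(\FF_q)$ has upper limit at most $c$. The previous paragraph, applied to the part of highest weight, shows that there are no positive weights. It also bounds by $c$ the sum of the squared geometric multiplicities in weight zero.

Take $t=-q^{1/2}$. By purity, the sheaf realization of $\alpha$ is obtained by sending a perverse sheaf of weight $i$ to $(-t)^i$ times its geometric class. This proves the statements about sheaves.

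For the Hodge realization, we use both signs of $t$ to separate the even and odd powers of $t$ in $\alpha$. Replacing $t^2$ by $[\mathbb{P}^1]-1$, each part becomes $t^{-l}(X^+-X^-)$. Let $\mathcal T$ be the open part of the model of $T$ over which the families $X^{\pm}$ are smooth. The absence of positive weights means that, for $i>l$, the groups $H^i$ of the fibers of $X^+$ and $X^-$ have the same Frobenius eigenvalues at every closed point of $\mathcal T$.

Take a point of $\mathcal T$ over a number field. By Chebotarev's theorem, the two Galois representations on $H^i$ have the same semisimplification. By the Hodge--Tate decomposition \cite{Faltings}, the two fibers have the same Hodge numbers in degree $i$. Hodge numbers are constant over the connected scheme $\mathcal T_\QQ$, so (1) follows.

The last assertion is obtained by applying (1) to $t^j\alpha$ for every $j$.
\end{proof}
\end{prop}

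\begin{cor}\label{cor:transfer}
The following statements hold in the sheaf and Hodge realizations.
\begin{enumerate}
\item The series $\Psi_\m$ are Laurent polynomials, $\Phi$ is symmetric, and $\Phi(\zz_\m(\uu))=\Gamma_\m\Psi_\m$.
\item If $\m$ is a partition, the exponents of $t$ in $\Psi_\m$ lie between $-K_\m$ and $K_\m$.
\end{enumerate}
\begin{proof}
The bounds on the exponents in Propositions \ref{prop:symmetric} and \ref{prop:polynomial} are uniform on $U$. Hence, coefficient by coefficient, (1) is the vanishing of expressions whose counting realizations vanish. The upper bound in (2) follows from Propositions \ref{prop:meansquare} and \ref{prop:transfer}. The lower bound follows because $Z_\m$ is invariant under $t\mapsto t^{-1}$, by the hard Lefschetz theorem in its relative and absolute forms, and so is $\Pi_\m$.
\end{proof}
\end{cor}

\section{The decomposition of the Eisenstein sheaves}\label{sec:decomposition}

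\subsection{The polar part}
We regard $Z_\m=\Psi_\m/\Pi_\m$ as a rational function of $t$, with scalars extended to an algebraic closure of $\QQ(s,\uu)$.

\begin{prop}\label{prop:interpolation}
Let $\m$ be a partition. In the sheaf and Hodge realizations, $Z_\m-R_\m$ is independent of $t$. It equals the coefficient of $t^{K_\m}$ in $\Psi_\m$.
\begin{proof}
The roots of $\Pi_\m$ are given by \eqref{eq:roots}, and they are simple. At such a root, the segments with centers $u_a$ and $u_b$ have exactly $j$ entries in common. Their union is the segment of length $m_a+m_b-j$ and center $t_0^{m_a-j}u_b$. Their intersection is the segment of length $j$ and center $t_0^{m_b-j}u_b$. Thus $\zz_\m(\uu)$ is a permutation of $\zz_{\m'}(\uu')$, and Corollary \ref{cor:transfer}(1) gives
$$
\Gamma_\m(t_0,\uu)\,\Psi_\m(t_0,\uu)=\Gamma_{\m'}(t_0,\uu')\,\Psi_{\m'}(t_0,\uu').
$$

Observe that $\Gamma_\m(t_0,\uu)\neq0$. Indeed, $t_0$ is transcendental over $\QQ(s)$, and each argument of $\xi$ in $\Gamma_\m$ either is an odd power of $t_0$ or involves a third variable. Therefore $R_\m$ is the sum of the principal parts of $Z_\m$ at the roots of $\Pi_\m$. By Corollary \ref{cor:transfer}(2), $Z_\m$ has no pole at $t=0$ or $t=\infty$. Hence $Z_\m-R_\m$ is constant, and we find its value by letting $t\to\infty$.
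\end{proof}
\end{prop}

\subsection{The simple constituents}
Let $P_{\m,\chi}$ be the coefficient of $t^0$ in the sheaf realization of $A_{\m,\chi}$. Proposition \ref{prop:interpolation} reads
\begin{equation}\label{eq:main}
Z_\m=\sum_\chi\chi(\uu)\,P_{\m,\chi}+R_\m.
\end{equation}
Let $\mathcal K_{>\m}$ be the $\ZZ[t^{\pm1}]$-span of the simple constituents of the sheaves $\Eis_{\m',\dd'}$, for all partitions $\m'$ with $\|\m'\|>\|\m\|$. Only these sheaves appear in $R_\m$.

\begin{lem}\label{lem:simple}
Each $P_{\m,\chi}$ is zero or the class of a simple perverse sheaf. The non-zero ones are pairwise distinct, and a non-zero $P_{\m,\chi}$ does not belong to $\mathcal K_{>\m}$.
\begin{proof}
Apply Propositions \ref{prop:meansquare} and \ref{prop:transfer} to $A_{\m,\chi}$. On each $U$, the class $P_{\m,\chi}$ is zero or, up to sign, simple. These classes are compatible with restriction, so the same holds on $\Bun_{N,D}$. For two different labels, the expressions $A_{\m,\chi}\pm A_{\m',\chi'}$ satisfy the hypothesis with $c=2$. If the two classes involved the same sheaf, one choice of sign would give a multiplicity $\pm2$, which is impossible.

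By \eqref{eq:main} and descending induction on $\|\m\|$, every simple sheaf in $\mathcal K_{>\m}$ has a label $(\m',\chi')$ with $\|\m'\|>\|\m\|$. Hence, if $P_{\m,\chi}=\pm[\cL]$, then $\cL$ is not in $\mathcal K_{>\m}$, and its multiplicity in $Z_\m$ is $\pm\chi(\uu)$. Multiplicities are non-negative, so the sign is positive.
\end{proof}
\end{lem}

\begin{lem}\label{lem:nonzero}
All the classes $P_{\m,\chi}$ are non-zero.
\begin{proof}
In this proof, we let the degree $D$ vary. First, we show that $P_{\m,\chi}\neq0$ for some $\chi$.

A cotangent vector $\vartheta:F\to F\otimes K_C$ annihilates the image of the differential of Laumon's map at $S_\bullet$ only if $\vartheta(S_a)\subseteq S_{a-1}\otimes K_C$ for all $a$ \cite{Laumon}. Thus, on the singular support of $\Eis_{\m',\dd'}$, the generic value of $\vartheta$ lies in a nilpotent orbit of dimension at most $N^2-\|\m'\|$.

Choose $\dd$ such that the slopes $d_a/m_a$ decrease with very large gaps. Near a bundle of this Harder--Narasimhan type, $\Eis_{\m,\dd}$ is the constant perverse sheaf on the stratum. The conormal space at a split point $\bigoplus_aF_a$ is $\bigoplus_{a<b}\mathrm{Hom}(F_b,F_a\otimes K_C)$. The bundles involved are globally generated, so this space contains a vector whose generic value lies in the Richardson orbit, of dimension $N^2-\|\m\|$. Hence $\Eis_{\m,\dd}$ has a constituent outside $\mathcal K_{>\m}$. By \eqref{eq:main}, some $P_{\m,\chi}$ is non-zero.

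Now, fix a point of $C$. Let $T^{-}$ and $T^+$ be the Hecke operators that sum over the lower and upper modifications of length one at this point, multiplied by $t^{1-N}$. Given a flag of subbundles, there are $q^{N-r_a}(q^{m_a}-1)/(q-1)$ lower modifications that decrease $d_a$, and they increase $\delta$ by $N-r_a-r_{a-1}$. Together with the dual count, this gives
$$
T^{\pm}Z_\m=\lambda^{\pm}Z_\m,\qquad\lambda^\pm=\sum_a[m_a]\,u_a^{\pm1}.
$$
The operators $T^{\pm}$ are a smooth pullback followed by a projective pushforward, so they take expressions to expressions. By Proposition \ref{prop:transfer}, the identity also holds for sheaves. Since $T^\pm$ sends each constituent of an Eisenstein sheaf to a summand of its image, $\mathcal K_{>\m}$ is stable under $T^{\pm}$. Therefore,
$$
\sum_\chi\chi(\uu)\,T^{\pm}P_{\m,\chi}\equiv\lambda^{\pm}\sum_\chi\chi(\uu)\,P_{\m,\chi}\pmod{\mathcal K_{>\m}}.
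$$

Suppose that $P_{\m,\chi'}\neq0$, and compare its multiplicities on both sides. We see that $P_{\m,\chi}\neq0$ for every $\chi$ that occurs in $\lambda^{\pm}\chi'$. These are the constituents of the tensor product of $\chi'$ with the standard representation of $G_\m$, or with its dual. The standard representation is faithful, so repeating the argument reaches every irreducible character.
\end{proof}
\end{lem}

We write $\cP_{\m,\chi}$ for the simple perverse sheaf of class $P_{\m,\chi}$.

\begin{thm}\label{thm:decomposition}
The sheaves $\cP_{\m,\chi}$, for $\m$ a partition of $N$ and $\chi$ an irreducible character of $G_\m$ of total degree $D$, are pairwise non-isomorphic. They are exactly the simple constituents of the Eisenstein sheaves on $\Bun_{N,D}$.
\begin{itemize}
\item If $\m$ is a partition, then $Z_\m=\sum_\chi\chi(\uu)\,[\cP_{\m,\chi}]+R_\m$.
\item The product $\Gamma_\m\Pi_\m Z_\m$ does not change when the pairs $(m_a,u_a)$ are permuted.
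\end{itemize}
\begin{proof}
The first formula is \eqref{eq:main}, and the second statement follows from Corollary \ref{cor:transfer}(1). By induction, they show that there are no other constituents. By Lemmas \ref{lem:simple} and \ref{lem:nonzero}, the sheaves $\cP_{\m,\chi}$ are distinct, and each one occurs in $Z_\m$ with multiplicity $\chi(\uu)$.
\end{proof}
\end{thm}

\begin{ex}\label{ex:complete}
For complete flags, it is convenient to take the principal parts in the variable $\tau=t+t^{-1}$. Put $\tau_0=t_0+t_0^{-1}$ and $v=t_0u_b$. Using \eqref{eq:pi}, we find
$$
R_{(1^N)}=\frac12\sum_{a<b}\ \sum_{t_0^2=u_a/u_b}\frac{\xi(t_0)}{\tau_0-\tau}\;Z_{(1^{N-2},2)}\big(t_0,(u_c)_{c\neq a,b},v\big)\prod_{c\neq a,b}\frac{\xi(v/u_c)}{v/u_c+u_c/v-\tau_0}.
$$
For $N=2$, we expand in powers of $t_0^{-1}$ and compare with \eqref{eq:zeta}. The result is
$$
\Eis_{(1,1),\dd}\cong\Big(H^{\bullet}(C^{(\delta)})[\delta]\otimes\CC[4g-4]\Big)\oplus\bigoplus_\chi\cP_{(1,1),\chi}.
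$$
The first summand is absent if $\delta<0$. The sum runs over the irreducible representations of $\GL_2(\CC)$ that have the weight $(d_1+g-1,\,d_2-g+1)$.
\end{ex}

\section{Hodge numbers of hyperquot schemes}\label{sec:hodge}

In this section, we use the Hodge realization. By Proposition \ref{prop:interpolation}, it is enough to know $Z_\m$ at a single value of $t$.

\subsection{The Hirzebruch genus}
At $t=-s$, the polynomial $H(Q)$ becomes $\chi_{-y}(Q)=\sum_i(-y)^i\chi(Q,\Omega_Q^i)$, with $y=s^2$. This is a characteristic number. We compute it with the localization method of Marian and Oprea \cite{MO}, which was extended to hyperquot schemes in \cite{MR,OSX}.

Fix integers $f_1,\ldots,f_N$ with sum $D$. Consider a chain $I_1\subset\ldots\subset I_k=\{1,\ldots,N\}$ with $|I_a|=r_a$, and integers $n_{a,i}\geq0$ for $a<k$ and $i\in I_a$. Introduce variables $\eta_{a,i}$ with the same indices, and $\epsilon_1,\ldots,\epsilon_N$. For a pair $\alpha=(a,i)$ with $a\leq k$ and $i\in I_a$, put
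$$
x_\alpha=\epsilon_i+\sum_{b=a}^{k-1}\eta_{b,i},\qquad e_\alpha=-f_i+\sum_{b=a}^{k-1}n_{b,i}.
$$
For distinct pairs $\alpha=(a,i)$ and $\alpha'=(a',i')$, let $\sigma_{\alpha\alpha'}$ be $1$ if $a'=a+1$, $-1$ if $a'=a<k$, and $0$ otherwise. Finally, let $\beta(x)=(1-ye^{-x})/(1-e^{-x})$, and let $J$ be the determinant, in the basis $d\eta_{a,i}$, of the quadratic form
$$
-\sum_{\alpha\neq\alpha'}\sigma_{\alpha\alpha'}\,\frac{\beta'}{\beta}(x_\alpha-x_{\alpha'})\,(dx_\alpha-dx_{\alpha'})^2.
$$

\begin{prop}\label{prop:chiy}
For $F$ general, $\chi_{-y}(Q_{\m,\dd}(F))$ is the value at $\epsilon=0$ of
$$
(1-y)^{(g-1)(r_1+\ldots+r_{k-1})}\sum_{I,\,n}\ \operatorname*{Res}_{\eta=0}\ J^g\prod_{\alpha\neq\alpha'}\beta(x_\alpha-x_{\alpha'})^{\sigma_{\alpha\alpha'}(e_\alpha-e_{\alpha'}+1-g)}\,d\eta.
$$
The sum is finite. It runs over the data such that $\sum_{i\in I_a}e_{(a,i)}=-(d_1+\ldots+d_a)$ for all $a$.
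\begin{proof}
By Hirzebruch--Riemann--Roch, $\chi_{-y}$ is the integral of the multiplicative class attached to $x\beta(x)$. Laumon's map is a proper map of smooth stacks with connected target. Hence the integral can be computed on any fiber, using its virtual class and its virtual tangent complex
$$
\sum_{a<k}\big(R\mathrm{Hom}(S_a,S_{a+1})-R\mathrm{Hom}(S_a,S_a)\big).
$$

We take the fiber over $\bigoplus_iL_i$, with $\deg L_i=f_i$, and apply virtual localization \cite{GP} for the diagonal torus. The fixed flags are $S_a=\bigoplus_{i\in I_a}L_i(-\sum_{b\geq a}D_{b,i})$, with $D_{b,i}$ effective of degree $n_{b,i}$. Thus the fixed components are the products $\prod C^{(n_{a,i})}$, and they are unobstructed \cite{MR}. We identify $\eta_{a,i}$ with the class of the divisors that contain a given point.

On a fixed component, the tangent complex is a signed sum of direct images of line bundles. Write the first Chern class of such a line bundle as $x+\omega+e[\mathrm{pt}]$, where $\omega$ is the mixed K\"unneth component and $\omega^2=-2\theta[\mathrm{pt}]$. Its direct image has Chern character $e^x(e+1-g-\theta)$. On it, the multiplicative class attached to a series $f$ takes the value
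$$
f(x)^{e+1-g}\exp\big(-\theta f'(x)/f(x)\big).
$$
We must use $f=\beta$ for the moving terms and $f=x\beta$ for the fixed ones. The diagonal terms $\alpha=\alpha'$ give the power of $1-y$.

By Poincar\'e's formula, the pushforward of $\phi(\eta)$ from $C^{(n)}$ to the Jacobian is the residue of $\phi(\eta)\,e^{\theta/\eta}\eta^{g-n-1}d\eta$. This factor turns $x\beta$ into $\beta$ in the remaining fixed terms. We are left with the integral, over a power of the Jacobian, of the exponential of the theta class attached to the quadratic form above. This integral is $J^g$.
\end{proof}
\end{prop}

\subsection{The recursion}

\begin{thm}\label{thm:hodge}
Let $F$ be a general bundle of rank $N$ and degree $D$. Form $Z_\m$ with the coefficients $t^{-\delta}H(Q_{\m,\dd}(F))$, and take $\xi(x)=(x+x^{-1}+s+s^{-1})^g$.
\begin{itemize}
\item If $\m$ is a partition, then $Z_\m(t,\uu)=Z_\m(-s,\uu)+R_\m(t,\uu)-R_\m(-s,\uu)$.
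\item The product $\Gamma_\m\Pi_\m Z_\m$ does not change when the pairs $(m_a,u_a)$ are permuted.
\end{itemize}
Together with Proposition \ref{prop:chiy}, these formulae determine the Hodge numbers of $Q_{\m,\dd}(F)$ for all $\m$ and $\dd$.
\begin{proof}
The first formula is Proposition \ref{prop:interpolation}, since $t=-s$ is not a root of $\Pi_\m$. The second statement follows from Corollary \ref{cor:transfer}(1). The coefficients of $Z_\m(-s,\uu)$ are $(-s)^{-\delta}\chi_{-s^2}(Q_{\m,\dd}(F))$, and they are given by Proposition \ref{prop:chiy}. The term $R_\m$ only involves partitions with a larger sum of squares. Hence the recursion starts at $Z_{(N)}=u_1^D$ and reaches every partition.
\end{proof}
\end{thm}

\begin{rmk}
Each $\Psi_\m$ is a Laurent polynomial whose exponents are bounded in advance. Thus, for fixed $g$, $N$ and $D$, finitely many Hirzebruch genera determine the Hodge numbers in all degrees.
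\end{rmk}

For $N=2$, these results reduce to classical ones. Example \ref{ex:complete} shows that, below the middle degree, the variety of line subsheaves of a general bundle has the Hodge numbers of $C^{(\delta)}$, in agreement with the Lefschetz theory of \cite{FL}. For large $\delta$, both varieties are bundles of projective spaces of dimension $\delta-g$ over a Picard variety.

\end{document}
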